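\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bk}{\bar{k}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title{Relative hyperbolicity of plane Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

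\begin{abstract}
We prove that the plane Cremona group over a finite field is hyperbolic relative to the stabilisers of finitely many fibrations of genus $0$ or $1$. This follows from a structure theorem valid over every perfect field, in particular over $\R$, in which algebraic subgroups take the place of finite ones. We also show that the automorphism group of any geometrically rational surface over a finite field is finitely presented and hyperbolic relative to virtually abelian subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The algebraic subgroups of the Cremona group $\Bir_k(\PP^2)$ are its closed subgroups of bounded degree. The maximal ones were classified over $\C$ in \cite{Bla09}, and the maximal infinite ones over $\R$ in \cite{RZ} and over perfect fields in \cite{SZ21}. The next question is how the whole group is put together from these bounded pieces.

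The group acts on an infinite-dimensional hyperbolic space \cite{Can11}, and this makes it acylindrically hyperbolic \cite{CL13,DGO17,Lon16}. Over a finite field it is a non-trivial free product \cite{LZ20} and embeds densely in a Neretin group \cite{GLU}. These results leave open how much of the group is negatively curved. We show that there are only three obstructions to hyperbolicity: algebraic subgroups, conic bundles, and surfaces with nef anticanonical class of square zero. Over a finite field the first one disappears.

A \emph{surface} will always be smooth, projective and geometrically rational. A \emph{fibration of genus $g$} on a surface $X$ is a rational map $X\dashrightarrow\PP^1$, taken up to $\PGL_2(k)$, whose general fibre on a resolution is connected of arithmetic genus $g$.

\begin{Thm}\label{thm:main}
Let $k$ be a finite field and $X$ a surface over $k$, for instance $X=\PP^2$. The fibrations of genus $0$ or $1$ on $X$ form finitely many $\Bir_k(X)$-orbits. Choose one fibration in each orbit, and let $P_1,\dots,P_r$ be those of their stabilisers that are infinite. Then $\Bir_k(X)$ is hyperbolic relative to $P_1,\dots,P_r$. Moreover:
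\begin{enumerate}
\item in genus $0$, the stabiliser has a subgroup of finite index that is the automorphism group of a smooth conic over $k(t)$;
\item in genus $1$, the stabiliser is virtually $\Z^s$ with $s\leq8$.
\end{enumerate}
\end{Thm}

For $X=\PP^2$ the conclusion fails over every infinite field. Indeed, the stabilisers of the two rulings of $\PP^1\times\PP^1$ then meet in the infinite group $\PGL_2(k)^2$, whereas distinct peripheral subgroups have finite intersection. The following statement survives. The classes that we call polarisations and cusps are described in Definition~\ref{def:vertices}.

\begin{Thm}\label{thm:graph}
Let $X$ be a surface over a perfect field $k$. The group $\Bir_k(X)$ acts on a connected Gromov hyperbolic graph $\cG$ whose vertices are nef divisor classes on birational models of $X$, each a polarisation or a cusp, with the following properties.
\begin{enumerate}
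\item The stabiliser of a polarisation is an algebraic subgroup, and every edge contains a polarisation.
\item The stabiliser of a cusp is the group of birational maps preserving a conic bundle, or is $\Aut_k(S)$ for a model $S$ with $-K_S$ nef and $K_S^2=0$.
\item Any two vertices $v,w$ of a circuit of length $n$ satisfy $v\cdot w\leq C(n)$, where $C(n)$ depends only on $n$.
\end{enumerate}
For $\Bir_\R(\PP^2)$ there are finitely many orbits of polarisations. Their stabilisers are $\PGL_3(\R)$, the automorphism group of the sphere $\mathcal Q_{3,1}$, and the automorphism groups of the conic bundles $\FF_n$, $0\leq n\leq33$, and $X_{[2]}$, the blow-up of the sphere in two conjugate points.
\end{Thm}

Automorphism groups of projective surfaces can be discrete and not finitely generated, both over $\C$ and over large fields of odd characteristic \cite{DO19,Ogu20}. Our method gives the following result, with no hypothesis on the anticanonical class.

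\begin{Thm}\label{thm:aut}
For any surface $Y$ over a finite field $k$, the group $\Aut_k(Y)$ is finitely presented and hyperbolic relative to finitely many virtually abelian subgroups. For any smooth projective rational surface $Y$ over $\overline{\FF}_p$, the group $\Aut(Y)/\Aut^\circ(Y)$ is finitely presented.
\end{Thm}

Theorem~\ref{thm:main} makes the theory of relatively hyperbolic groups available for Cremona groups. Here are three consequences; the last one applies in particular to $k=\R$.

\begin{Cor}\label{cor}\leavevmode
\begin{enumerate}
\item $\Bir_{\FF_q}(\PP^2)$ is an increasing union of finitely presented groups that are hyperbolic relative to virtually linear subgroups.
\item $\Bir_{\overline{\FF}_p}(\PP^2)$ satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures.
\item For any field $k$ and any finite set $\Sigma\subset\Bir_k(\PP^2)$, some homomorphism from $\langle\Sigma\rangle$ to a word-hyperbolic group is injective on $\Sigma$.
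\end{enumerate}
\end{Cor}

We do not answer Cantat's question whether finitely generated subgroups of $\Bir_k(\PP^2)$ are residually finite (see \cite{Cor13}). Part (3) does not settle it, since hyperbolic groups need not be residually finite \cite{OAI26}.

The closest earlier work is that of Lonjou, over algebraically closed fields. In \cite{Lon19a} she studies a convex set of classes cut out by positivity conditions, including the anticanonical inequality used below. She finds that its Vorono\"i cells go to infinity at pencils of lines and at anticanonical classes of nine points. In \cite{Lon19b} she deduces that an associated graph is hyperbolic. Disjoint horoballs centred at integral isotropic classes are used in \cite{CGL21}. For K3 and related surfaces, statements like Theorem~\ref{thm:aut} follow from the cone conjecture \cite{Kik24}.

Two ingredients lead to relative hyperbolicity. The first is a reduction theorem over the ground field (Proposition~\ref{prop:reduction}), which rests on the Noether--Fano type identity~\eqref{eq:identity}. The second is the bound on circuits (Proposition~\ref{prop:circuits}).

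\section{First steps}

Until the end of Section~\ref{sec:graph}, $k$ is a perfect field, $X$ is a surface over $k$ and $\Gamma=\Bir_k(X)$.

\subsection{Classes on all models}

A \emph{model} is a surface $Y$ with a birational map $Y\dashrightarrow X$ over $k$. We write $\Pic(Y)$ for the Galois-invariant part of $\Pic(Y_{\bk})$. Let
\[\cZ=\varinjlim\Pic(Y)\]
be the limit over all models under pull-back by birational morphisms. We identify a class with its pull-backs.

The intersection form, nefness and the linear form $c\mapsto K\cdot c:=K_Y\cdot c$ are compatible with pull-back. They are therefore defined on $\cZ_\R=\cZ\otimes\R$ and preserved by $\Gamma$. The intersection form is integral on $\cZ$.

Let $\HH$ be the set of $c\in\cZ_\R$ with $c^2=1$ that meet ample classes positively, with the metric $\cosh\dist(c,c')=c\cdot c'$. By the Hodge index theorem, $\HH$ is a directed union of finite-dimensional real hyperbolic spaces. In particular, each side of a geodesic triangle lies within distance $1$ of the union of the other two. For $c,c'\in\HH$ and nef classes $v,w$ we have
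\begin{equation}\label{eq:basic}
c'\cdot v\leq e^{\dist(c,c')}\,c\cdot v,\qquad v\cdot w\leq2(c\cdot v)(c\cdot w).
\end{equation}
Both inequalities follow from the Cauchy--Schwarz inequality in the negative definite space $c^\perp$. We put
\[\cN=\{c\in\HH\mid c\text{ is nef and }K\cdot c\leq0\},\qquad\cN_Y=\cN\cap\Pic(Y)_\R.\]
A geodesic segment consists of the normalised positive combinations of its ends, so these sets are convex. They are invariant under $\Gamma$ and $\Aut_k(Y)$, respectively.

The contraction of a $K$-negative extremal ray of a surface $S$ over $k$ is of one of three kinds \cite[III.2]{Kol96}:
\begin{itemize}
\item the blow-down of a Galois orbit of disjoint $(-1)$-curves;
\item a conic bundle, with $\Pic(S)$ of rank $2$ and $K_S^2\leq8$;
\item the map to a point, with $S$ del Pezzo, $\Pic(S)$ of rank $1$ and $K_S^2\leq9$.
\end{itemize}
In the last two cases $S$ is a \emph{Mori fibre space}. On a conic bundle, $f$ denotes the class of a geometric fibre, so $f^2=0$ and $K_S\cdot f=-2$.

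\begin{Lem}\label{lem:dense}
The set $\cN_Y$ is non-empty, and the classes that are ample on $Y$ are dense in it.
\end{Lem}
\begin{proof}
Choose a birational morphism from $Y$ to a Mori fibre space $S$. Either $-K_S$ or $f$ is a nef class on which $K$ is negative. Adding a small ample class of $Y$, we get an ample class $A$ with $K\cdot A<0$. Its normalisation lies in $\cN_Y$, and any $c\in\cN_Y$ is the limit of the normalisations of $c+tA$ as $t\to0^+$.
\end{proof}

\subsection{Polarisations and cusps}

\begin{Def}\label{def:vertices}
Let $S$ be a model. The following classes of $\cZ$ are \emph{carried by $S$}.
\begin{enumerate}
\item If $S$ is del Pezzo of Picard rank $1$, then $H=-K_S$ is a \emph{polarisation}.
\item If $S$ is a conic bundle of Picard rank $2$, then $f$ is a \emph{cusp of genus $0$}. The class $H=-K_S+32f$ is a \emph{polarisation} provided that it is ample and $K\cdot H\leq0$.
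\item If $-K_S$ is nef and $K_S^2=0$, then $-K_S$ is a \emph{cusp of genus $1$}.
\end{enumerate}
Let $\cV$ be the set of all polarisations and cusps. Let $\cV_Y\subset\cV$ consist of those carried by a model $S$ for which $Y\dashrightarrow S$ is a morphism.
\end{Def}

Every $v\in\cV$ is nef with $K\cdot v\leq0$. A polarisation satisfies $1\leq H^2\leq136$, and we write $\hat H=H/\sqrt{H^2}\in\cN$.

\begin{Lem}\label{lem:vertices}\leavevmode
\begin{enumerate}
\item If $F$ is a cusp and $v\in\cV\setminus\{F\}$, then $F\cdot v\geq1$.
\item The stabiliser in $\Gamma$ of a polarisation $H$ carried by $S$ is the group of automorphisms of $S$ fixing $H$. It is an algebraic subgroup.
\item The stabiliser of a cusp of genus $0$ is the group of birational maps preserving the conic bundle. The stabiliser of a cusp $-K_S$ of genus $1$ is $\Aut_k(S)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Over $\bk$, each cusp has intersection number $1$ with some curve: a section in genus $0$, and a $(-1)$-curve in genus $1$. Hence distinct cusps are not proportional. By the Hodge index theorem, the integer $F\cdot v$ is positive.

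(2) Let $g\in\Gamma$, seen as a map of $S$, and resolve it by morphisms $p,q\colon W\to S$ with $q=gp$. If $p^*H=q^*H$, then $p$ and $q$ contract the same curves, so $g$ is an automorphism. The automorphisms fixing an ample class form a closed subgroup of some $\PGL_N$.

(3) In genus $0$, the linear system $|f|$ over $\bk$ defines the fibration, which gives the claim. In genus $1$, write $K_W=p^*K_S+E_p=q^*K_S+E_q$. The divisors $E_p,E_q$ are effective, and their supports are the exceptional loci of $p,q$. If $g$ fixes $-K_S$, they are linearly equivalent. As $h^0(E_p)=1$, they are equal, so $g$ is an automorphism. The converse is clear.
\end{proof}

\subsection{Hyperbolic graphs}

A \emph{circuit} in a graph is a closed path of length at least $3$ with no repeated vertex. A graph is \emph{fine} if each edge lies in only finitely many circuits of each length.

\begin{Def}[\cite{Bow12}]\label{def:RH}
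Let a countable group $G$ act on a connected, fine, hyperbolic graph, with finite edge stabilisers and finitely many orbits of edges. Then $G$ is \emph{hyperbolic relative to} representatives of the conjugacy classes of infinite vertex stabilisers.
\end{Def}

Finite generation is not required. By \cite[Theorem 5.1]{Hru10}, this agrees with the other usual definitions, including that of \cite{Osi06}.

\begin{Lem}[{\cite[Proposition 3.1]{Bow14}}]\label{lem:guess}
Let $\cG$ be a connected graph and $b\geq0$. Suppose that for all vertices $v,w$ we are given a connected subgraph $L(v,w)$ containing them, such that
\begin{itemize}
\item $L(v,w)$ lies within distance $b$ of $L(v,u)\cup L(u,w)$ for every vertex $u$;
\item $L(v,w)$ has diameter at most $b$ in $\cG$ when $v,w$ are equal or adjacent.
\end{itemize}
Then $\cG$ is hyperbolic.
\end{Lem}

\section{Reduction of nef classes}

We show that each class of $\cN$ has small degree with respect to a cusp or bounded degree with respect to a polarisation. For a birational morphism $Y\to S$, let $e_i\in\Pic(Y_{\bk})$ be the total transforms of the exceptional curves, indexed by the geometric points blown up. They are orthogonal to one another and to $\Pic(S)$, with $e_i^2=-1$ and $K_Y=K_S+\sum e_i$.

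\begin{Lem}\label{lem:mmp}
Let $c\in\Pic(Y)_\R$ be ample. There is a birational morphism $Y\to S$ to a Mori fibre space such that
\[c=c_S-\sum_im_ie_i,\qquad c_S=-\mu K_S+\nu f,\qquad\mu>0,\quad\nu\geq0,\quad0<m_i\leq\mu,\]
with $c_S$ ample on $S$. Here $\nu=0$ if $\Pic(S)$ has rank $1$. Moreover, $Y\to S$ factors through a model $S'$ obtained from $S$ by blowing up exactly the points with $m_i>\mu/2$.
\end{Lem}
\begin{proof}
We run the minimal model program with scaling, starting from $(Y_0,c_0)=(Y,c)$. Given an ample class $c_j$ on $Y_j$, let $\mu_j>0$ be the largest number such that $c_j+\mu_jK_{Y_j}$ is nef. It exists because $K_{Y_j}$ is not nef. The class $c_j+\mu_jK_{Y_j}$ vanishes on an extremal ray. This ray is $K$-negative since $c_j$ is ample, and we contract it.

Suppose that the contraction $Y_j\to Y_{j+1}$ is birational. The push-forward $c_{j+1}$ of $c_j$ is ample, and $c_j$ has degree $\mu_j$ on each contracted $(-1)$-curve. The class $c_{j+1}+\mu_jK_{Y_{j+1}}$ pulls back to $c_j+\mu_jK_{Y_j}$, so it is nef. Hence $\mu_{j+1}\geq\mu_j$.

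After finitely many steps we reach a Mori fibre space $S=Y_l$. With $\mu=\mu_l$, the class $c_l+\mu K_S$ is nef and trivial on the fibres, so it is $0$ or $\nu f$ with $\nu\geq0$. The multiplicities $m_i$ are the numbers $\mu_j$, $j<l$. For $S'$ we take the first $Y_j$ with $\mu_j>\mu/2$.
\end{proof}

\begin{Lem}\label{lem:nef}
Let $S$ be a model with $K_S^2=0$. If some nef class $c\in\HH$ satisfies $c\cdot(-K_S)<1/\sqrt3$, then $-K_S$ is nef.
\end{Lem}
\begin{proof}
We work over $\bk$. By Riemann--Roch there is a divisor $D\in|-K_S|$. Suppose that an irreducible curve $C$ has $D\cdot C<0$. Then $D-C$ is effective, and it is non-zero because $D^2=0$. As $S$ is rational,
\[p_a(C)=h^0(K_S+C)=h^0(C-D)=0.\]
By adjunction, $C^2=-n$ and $D\cdot C=2-n$ with $n\geq3$. The $\mathbb Q$-divisor $P=D-\frac{n-2}{n}C$ is effective and $P^2=(n-2)^2/n\geq1/3$. Nefness of $c$ and the Hodge index theorem give $c\cdot D\geq c\cdot P\geq1/\sqrt3$, a contradiction.
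\end{proof}

\begin{Prop}\label{prop:reduction}
Let $Y$ be a model and $c\in\cN_Y$. Then $\cV_Y$ contains a cusp $F$ with $c\cdot F\leq1/2$ or a polarisation $H$ with $c\cdot H\leq2176$.
\end{Prop}
\begin{proof}
By Lemma~\ref{lem:dense} there is an ample class in $\cN_Y$ within distance $\log2$ of $c$. By \eqref{eq:basic}, it suffices to treat an ample class $c$ and obtain the bounds $1/4$ and $1088$.

Write $c$ as in Lemma~\ref{lem:mmp}, and put $d=K_S^2$ and $\kappa=-K\cdot c\geq0$. Then
\[\kappa=\mu d+2\nu-\sum m_i,\qquad1=c^2=\mu^2d+4\mu\nu-\sum m_i^2.\]
Eliminating $d$ gives
\begin{equation}\label{eq:identity}
1=\mu\kappa+2\mu\nu+\sum m_i(\mu-m_i),
\end{equation}
and every term on the right is non-negative. We distinguish three cases.

\emph{Case 1: $\mu\geq8$.} Let $I=\{i\mid m_i>\mu/2\}$ and put
\[a=\sum_{i\in I}(\mu-m_i),\qquad b=\sum_{i\notin I}m_i.\]
Since $m_i(\mu-m_i)\geq\frac\mu2\min(m_i,\mu-m_i)$, the identity \eqref{eq:identity} yields
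\[\kappa+2\nu+a+b\leq2/\mu.\]
The formula for $\kappa$ reads $\mu(d-|I|)=\kappa-2\nu-a+b$. So the integer $d-|I|$ has absolute value at most $2/\mu^2<1$, and $d=|I|$.

The model $S'$ of Lemma~\ref{lem:mmp} therefore has $K_{S'}^2=0$. The class $F=-K_{S'}=-K_S-\sum_{i\in I}e_i$ satisfies
\[c\cdot F=\mu d+2\nu-\sum_{i\in I}m_i=2\nu+a\leq2/\mu\leq1/4.\]
It is nef by Lemma~\ref{lem:nef}, so it is a cusp in $\cV_Y$.

\emph{Case 2: $\mu<8$ and $\Pic(S)$ has rank $1$.} The polarisation $H=-K_S$ satisfies $c\cdot H=\mu d<72$.

\emph{Case 3: $\mu<8$ and $S$ is a conic bundle.} If $\mu\leq1/8$, then $c\cdot f=2\mu\leq1/4$ and we are done. Otherwise \eqref{eq:identity} gives $\nu/\mu\leq1/(2\mu^2)<32$. Hence
\[H=-K_S+32f=c_S/\mu+(32-\nu/\mu)f\]
is ample on $S$. From $\kappa\geq0$ we get $d\geq-2\nu/\mu>-64$, so $K\cdot H=-d-64<0$ and $H$ is a polarisation. Finally $\mu H-c_S$ is nef, so
\[c\cdot H=c_S\cdot H\leq\mu H^2<8\cdot136=1088.\qedhere\]
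\end{proof}

\section{The graph of polarisations and cusps}\label{sec:graph}

To each cusp $F$ and each polarisation $H$ we attach a \emph{region}:
\[U_F=\{c\in\cN\mid c\cdot F\leq1/2\},\qquad U_H=\{c\in\cN\mid c\cdot H\leq4000\}.\]
These are the intersections of $\cN$ with a horoball and a ball, so they are convex. They are non-empty: $U_H$ contains $\hat H$, and $U_F$ contains the normalisation of $c+tF$ for $c\in\cN$ and large $t$.

\begin{Def}
The graph $\cG$ has vertex set $\cV$, and two distinct vertices are adjacent when their regions meet. For a model $Y$, the graph $\cG_Y$ is defined in the same way from $\cV_Y$ and $\cN_Y$.
\end{Def}

The groups $\Gamma$ and $\Aut_k(Y)$ act on $\cG$ and $\cG_Y$, respectively. We write this section for $\cG$. Since Proposition~\ref{prop:reduction} produces a vertex in $\cV_Y$, all statements and proofs apply to $\cG_Y$ without change.

\begin{Lem}\label{lem:cover}\leavevmode
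\begin{enumerate}
\item The regions of two distinct cusps are at distance at least $\log2$. In particular, every edge contains a polarisation.
\item Every geodesic segment in $\cN$ of length at most $1/2$ lies in a single region.
\item If $U_v$ and $U_w$ contain points at distance at most $1$, then $v$ and $w$ are at distance at most $3$ in $\cG$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) For $c\in U_F$ and $c'\in U_{F'}$, Lemma~\ref{lem:vertices} and \eqref{eq:basic} give
\[1\leq F\cdot F'\leq2(c\cdot F)(c\cdot F')\leq\tfrac12e^{\dist(c,c')}.\]

(2) If each point of the segment lies in the region of a cusp, then this cusp is always the same, because $1/2<\log2$. Otherwise, by Proposition~\ref{prop:reduction}, some point $c$ of the segment has $c\cdot H\leq2176$ for a polarisation $H$. As $2176\,e^{1/2}<4000$, the segment lies in $U_H$.

(3) Cut the segment between the two points in half and apply (2).
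\end{proof}

\begin{Prop}\label{prop:hyperbolic}
The graph $\cG$ is connected and hyperbolic.
\end{Prop}
\begin{proof}
Pick a point $p_v\in U_v$ for each vertex $v$. Let $L(v,w)$ be the full subgraph on the vertices whose regions meet the segment $[p_v,p_w]$. Cutting this segment into short pieces, we get from Lemma~\ref{lem:cover}(2) a path from $v$ to $w$ in $L(v,w)$ whose regions cover the segment. Any other vertex of $L(v,w)$ is adjacent to this path. So $L(v,w)$ and $\cG$ are connected.

The segment $[p_v,p_w]$ lies within distance $1$ of $[p_v,p_u]\cup[p_u,p_w]$. By Lemma~\ref{lem:cover}(3), each vertex of $L(v,w)$ is within distance $3$ of $L(v,u)\cup L(u,w)$.

If $v,w$ are equal or adjacent, pick $z\in U_v\cap U_w$. Then $[p_v,p_w]$ lies within distance $1$ of $[p_v,z]\cup[z,p_w]\subset U_v\cup U_w$. So each vertex of $L(v,w)$ is within distance $3$ of $v$ or $w$. Lemma~\ref{lem:guess} applies with $b=8$.
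\end{proof}

\begin{Prop}\label{prop:circuits}
There is a constant $C(n)$ such that $v\cdot w\leq C(n)$ for any two vertices $v,w$ of a circuit of length $n$.
\end{Prop}
\begin{proof}
Define $R>0$ by $\cosh R=4000$. The region $U_H$ lies in the ball of radius $R$ about $\hat H$. So adjacent polarisations satisfy $\dist(\hat H,\hat H')\leq2R$, and a cusp $F$ adjacent to $H$ satisfies $\hat H\cdot F\leq e^R/2$.

Let $H,F,H'$ be consecutive vertices of the circuit, with $F$ a cusp. We bound $\dist(\hat H,\hat H')$ by working in the upper half-space model with $F$ at infinity. For $c\in\HH$, put $h(c)=1/(c\cdot F)$ and $\sigma(c)=h(c)c$. The intersection form is negative semidefinite on $F^\perp$,  so $\delta(x,y)=\sqrt{-(x-y)^2}$ is a pseudo-metric on the hyperplane $\{x\cdot F=1\}$. Expanding the square gives
\begin{equation}\label{eq:halfspace}
\delta(\sigma(c),\sigma(c'))^2=2h(c)h(c')\cosh\dist(c,c')-h(c)^2-h(c')^2.
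\end{equation}

We claim that $\sigma(U_v)$ has $\delta$-diameter at most $34e^R$ for every vertex $v\neq F$. Recall that $F\cdot v\geq1$. If $v$ is a cusp and $c\in U_v$, then
\[\delta\Big(\sigma(c),\frac{v}{F\cdot v}\Big)^2=2h(c)\,\frac{c\cdot v}{F\cdot v}-h(c)^2\leq h(c)-h(c)^2\leq\frac14.\]
If $v$ is a polarisation and $c\in U_v$, then $h(\hat v)\leq\sqrt{136}<12$, and $h(c)\leq12e^R$ by \eqref{eq:basic}. Now \eqref{eq:halfspace} gives $\delta(\sigma(c),\sigma(\hat v))^2\leq288e^{2R}<(17e^R)^2$. This proves the claim.

Removing $F$ from the circuit leaves a path from $H$ to $H'$ on which consecutive regions meet. By the claim,
\[\delta(\sigma(\hat H),\sigma(\hat H'))\leq34ne^R.\]
As $H$ and $H'$ are adjacent to $F$, both $h(\hat H)$ and $h(\hat H')$ lie in $[2e^{-R},12]$. Hence \eqref{eq:halfspace} bounds $\dist(\hat H,\hat H')$ in terms of $n$.

No two cusps are adjacent. So the points $\hat H$ given by the polarisations of the circuit are at mutual distances bounded in terms of $n$. Each cusp $F$ of the circuit has $\hat H\cdot F\leq e^R/2$ for one of them. The result follows from \eqref{eq:basic} and $H^2\leq136$.
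\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The general statement follows from Lemmas~\ref{lem:vertices} and~\ref{lem:cover} and Propositions~\ref{prop:hyperbolic} and~\ref{prop:circuits}.

Two polarisations lie in the same orbit as soon as the pairs $(S,H)$ are isomorphic over $k$. The $\R$-rational Mori fibre spaces are $\PP^2$, $\mathcal Q_{3,1}$, the $\FF_n$ and $X_{[2]}$ \cite[\S2.2]{RZ}. On $\FF_n$, the class $-K+32f$ has degree $34-n$ on a minimal section, so it is ample exactly for $n\leq33$. An automorphism fixes $-K+32f$ if and only if it fixes $f$. This gives the list of stabilisers.
\end{proof}

\section{Cremona groups over finite fields}

From now on $k$ is finite, unless stated otherwise. We verify the conditions of Definition~\ref{def:RH} and then identify the cusps with fibrations.

\begin{Lem}\label{lem:finite}\leavevmode
\begin{enumerate}
\item For a model $S$ and an integer $N$, there are finitely many birational morphisms $W\to S$ blowing up at most $N$ geometric points, up to isomorphism over $S$.
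\item For a polarisation $H$ and a number $T$, there are finitely many nef classes $v\in\cZ$ with $v\cdot H\leq T$.
\item There are finitely many isomorphism classes of pairs $(S,H)$, where $H$ is a polarisation carried by $S$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) A surface over $k$ has finitely many closed points of bounded degree. The claim follows by induction on $N$.

(2) Let $S$ carry $H$, and write $v=v_S-\sum m_ie_i$ on a blow-up of $S$. The class $v_S$ is nef with $v_S\cdot H\leq T$, so it lies in a finite subset of $\Pic(S)$. The $m_i=v\cdot e_i$ are non-negative integers with $\sum m_i^2\leq v_S^2\leq T^2$.

If the $j$-th point is infinitely near the $i$-th, then $e_i-e_j$ is effective, so $m_j\leq m_i$. Thus the points with $m_i>0$ can be blown up on their own. They form a Galois-invariant set of at most $T^2$ points, and $v$ is a class on their blow-up. Now apply (1).

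(3) Reider's theorem holds for rational surfaces in every characteristic \cite{SB91}, so $K_S+4H$ is very ample. As $\mathrm{Br}(k)=0$, it is the class of a line bundle over $k$. Its square is at most $9+16\cdot136$. So it embeds $S$ with bounded degree in a projective space of bounded dimension, where $S$ is cut out by equations of bounded degree. Over a finite field there are finitely many such subvarieties, and the embedding determines $H$.
\end{proof}

\begin{Prop}\label{prop:fine}
The graph $\cG$ is fine, and $\Gamma$ acts on it with finitely many orbits of vertices and of edges. The stabilisers of edges and of polarisations are finite. The same holds for the action of $\Aut_k(Y)$ on $\cG_Y$.
\end{Prop}
\begin{proof}
By Lemma~\ref{lem:vertices}(2), the stabiliser of a polarisation $H$ lies in some $\PGL_N(k)$, so it is finite. Every edge contains a polarisation $H$, so edge stabilisers are finite too. The vertices $v$ of the circuits of length $n$ through this edge satisfy $v\cdot H\leq C(n)$. They lie in a finite set by Lemma~\ref{lem:finite}(2), so the graph is fine.

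By the first paragraph of the proof of Proposition~\ref{prop:circuits}, the neighbours $v$ of $H$ also have bounded $v\cdot H$. Hence $H$ has finite valence. It remains to show that there are finitely many orbits of polarisations. There are then finitely many orbits of edges, and also of vertices because the graph is connected.

For $\Gamma$, this is Lemma~\ref{lem:finite}(3). For $\Aut_k(Y)$, fix one of the finitely many pairs $(S,H)$. All birational morphisms $\eta\colon Y\to S$ blow up the same number of geometric points. By Lemma~\ref{lem:finite}(1), there are finitely many of them up to composition with $\Aut_k(Y)$. So the classes $\eta^*H$ form finitely many orbits.
\end{proof}

The next lemma is a known feature of finite fields; compare \cite{Tot09}.

\begin{Lem}\label{lem:fibrations}
The cusps correspond $\Gamma$-equivariantly and bijectively to the fibrations of genus $0$ or $1$ on $X$.
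\end{Lem}
\begin{proof}
A fibration is determined by the ray spanned by its fibre class, and a ray contains at most one cusp. So we have to show that cusps and fibrations of genus at most $1$ span the same rays. Recall that every smooth curve of genus $0$ over $k$ is $\PP^1$.

A relatively minimal model of a fibration of genus $0$ is a conic bundle of Picard rank $2$, and conversely. On a relatively minimal model $S$ of a fibration of genus $1$, the canonical bundle formula shows that $K_S$ is a rational multiple of the fibre class. The multiple is negative because $S$ is geometrically rational. So $-K_S$ is a cusp.

Conversely, let $-K_S$ be a cusp, and take $D\in|-K_S|$ defined over $k$. Since $D$ is nef and $D^2=0$, the line bundle $\cO_D(D)$ has degree zero on each component of $D$. As $k$ is finite, it has finite order $m$. This gives an exact sequence
\[H^1(\cO_S(mD))\longrightarrow H^1(\cO_D)\longrightarrow H^2(\cO_S((m-1)D))=0.\]
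Here $H^1(\cO_D)\simeq H^2(\cO_S(K_S))\neq0$, so $h^1(mD)\geq1$. Since $\chi(mD)=1$ and $h^2(mD)=0$, we get $h^0(mD)\geq2$.

The moving part $M$ of $|mD|$ is nef and non-zero, and $M\cdot D=0$. By the Hodge index theorem it is proportional to $D$. Hence $M^2=0$, and $|M|$ has no base point. Its Stein factorisation is a fibration whose fibres are orthogonal to $K_S$, so it has genus $1$.
\end{proof}

\begin{Lem}\label{lem:abelian}
Let $Y$ be a model of Picard rank $\rho$ and $F\in\Pic(Y)$ a cusp. The stabiliser of $F$ in $\Aut_k(Y)$ is virtually $\Z^s$ with $s\leq\rho-2$.
\end{Lem}
\begin{proof}
The kernel of the action of $\Aut_k(Y)$ on $\Pic(Y)$ fixes an ample class, so it is finite. The image of the stabiliser is a discrete group of isometries of a horosphere, which is a Euclidean space of dimension $\rho-2$. We conclude by Bieberbach's theorem, since an extension of $\Z^s$ by a finite kernel is virtually $\Z^s$.
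\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:hyperbolic} and~\ref{prop:fine}, the action of the countable group $\Gamma$ on $\cG$ satisfies Definition~\ref{def:RH}. There are finitely many orbits of cusps, and only cusps can have infinite stabiliser. By Lemma~\ref{lem:fibrations}, their stabilisers are those of the fibrations of genus $0$ or $1$.

In genus $0$, the stabiliser acts on the base through the finite group $\PGL_2(k)$, and the kernel is the automorphism group of the generic fibre. In genus $1$, the stabiliser is $\Aut_k(S)$ with $K_S^2=0$. The Picard rank of $S$ is at most $10$, and Lemma~\ref{lem:abelian} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
Take $X=Y$ and use the action on $\cG_Y$. By Propositions~\ref{prop:hyperbolic} and~\ref{prop:fine} and Lemma~\ref{lem:abelian}, the group $\Aut_k(Y)$ is hyperbolic relative to finitely many finitely generated virtually abelian groups. It is finitely presented relative to them \cite{Osi06}, hence finitely presented.

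Now let $Y$ be a rational surface over $\overline{\FF}_p$. Choose a finite field $k$ over which $Y$ and generators of its Picard group are defined, and let $\varphi$ be the Frobenius of $k$. Put $A=\Aut(Y)/\Aut^\circ(Y)$. The kernel $\Phi$ of the action of $A$ on the Picard group is finite, and $\varphi$ acts trivially on $A/\Phi$. The map $a\mapsto\varphi(a)a^{-1}$ therefore embeds $A/A^\varphi$ in $\Phi$, so $A^\varphi$ has finite index in $A$. By Lang's theorem, $\Aut_k(Y)\to A^\varphi$ is onto, and its kernel is finite. So $A^\varphi$ and $A$ are finitely presented.
\end{proof}

\begin{center}$\ast\ast\ast$\end{center}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) We adapt the argument of \cite[Theorem 2.44]{Osi06}. By Theorem~\ref{thm:main}, the group $\Gamma=\Bir_{\FF_q}(\PP^2)$ has a relative presentation $\langle T,P_1,\dots,P_r\mid\mathcal R\rangle$ with $T$ and $\mathcal R$ finite. Its coned-off Cayley graph with respect to $T$ is fine and hyperbolic \cite{Hru10}.

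Every finite subset of $P_i$ lies in a finitely presented, virtually linear subgroup $A_i$. In genus $1$ we take $A_i=P_i$. In genus $0$, the given elements act by automorphisms on the conic bundle over $\PP^1\setminus\Delta$, for some finite $\PGL_2(\FF_q)$-invariant set $\Delta$ of closed points. We enlarge $\Delta$ so that it contains the discriminant and at least three other points. Let $A_i$ consist of all elements of $P_i$ that act by automorphisms over $\PP^1\setminus\Delta$. It has a subgroup of finite index that is $\Delta$-arithmetic in a form of $\PGL_2$ over $\FF_q(t)$. The local ranks add up to at least $3$, so $A_i$ is finitely presented \cite{Beh98}.

Let $\Sigma\subset\Gamma$ be finite, and write its elements as words. Choose the $A_i$ so that they contain all letters from $P_i$ that occur in these words or in $\mathcal R$. The group
\[\Gamma'=\langle T,A_1,\dots,A_r\mid\mathcal R\rangle\]
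is finitely presented. Each $A_i$ embeds in it, because $A_i$ embeds in $\Gamma$. Comparing presentations, we see that $\Gamma$ is obtained by amalgamating $\Gamma'$ with each $P_i$ along $A_i$. In particular $\Sigma\subset\Gamma'\subset\Gamma$.

The coned-off Cayley graph of $\Gamma$ is a union of translates of that of $\Gamma'$, glued at cone points in the pattern of the Bass--Serre tree. The graph of $\Gamma'$ is thus a convex subgraph, so it is fine and hyperbolic. Hence $\Gamma'$ is hyperbolic relative to the $A_i$. As $\Gamma$ is countable, (1) follows.

(2) By \cite{Rue16}, the Farrell--Jones conjectures hold for groups that virtually embed in some $\mathrm{GL}_N(\FF_q(t))$, and hence for the $P_i$. By \cite{Bar17}, they pass from the peripheral subgroups to a countable relatively hyperbolic group. They also pass to directed unions, and $\Bir_{\overline{\FF}_p}(\PP^2)$ is the directed union of the groups $\Bir_{\FF_{p^n}}(\PP^2)$.

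(3) We first reduce to a finite field, as in \cite{Cor13}. Represent the elements of $\Sigma$ and their inverses by triples of homogeneous polynomials over a finitely generated subring $B\subset k$. The formal composition of the triples of $g$ and $g^{-1}$, in either order, is $(Qx_0,Qx_1,Qx_2)$ for some $Q\neq0$. The triples of two distinct elements of $\Sigma$ have a non-zero $2\times2$ minor.

Choose a maximal ideal of $B$ modulo which these finitely many polynomials remain non-zero. Its residue field is a finite field $\FF_q$. The reduced triples define birational maps, and those coming from $\Sigma$ are distinct. A relation in $\langle\Sigma\rangle$ says that a formal composition is proportional to $(x_0,x_1,x_2)$. This persists after reduction, and the reduced composition is non-zero because its factors are dominant. So reduction gives a homomorphism $\langle\Sigma\rangle\to\Bir_{\FF_q}(\PP^2)$ that is injective on $\Sigma$.

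We may now assume that $\Sigma\subset\Gamma'$, with $\Gamma'$ as in (1). The $A_i$ are residually finite by Malcev's theorem. So they have normal subgroups $N_i$ of finite index avoiding any given finite set of non-trivial elements. By the Dehn filling theorem \cite[Theorem 1.1]{Osi07}, for a suitable such choice the map
\[\Gamma'\longrightarrow\Gamma'/\langle\langle N_1,\dots,N_r\rangle\rangle\]
is injective on $\Sigma$, and its target is hyperbolic relative to the finite groups $A_i/N_i$. The target is therefore word-hyperbolic.
\end{proof}

\end{document}
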